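\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Prob}[Thm]{Problem}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calH{\mathcal{H}}
\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\calU{\mathcal{U}}
\def\tfib{\operatorname{tfib}}

\begin{document}
\title[Stable cohomology of spaces of surfaces in 4-manifolds]{Finite type relations for tubes, surfaces in 4-manifolds and stable knot space cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Configuration space integrals give infinitely many cohomology classes of the space of long 2-knots in $\R^4$, but they give only lower bounds for its cohomology. We show that the homology of spaces of surfaces in dimension four can be determined completely, over the integers and in every degree, once trivial handles are added.

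Consider the surfaces in a compact 4-manifold that bound a given non-empty link, are connected, and whose peripheral subgroup is the whole knot group. We prove that the stable homology of the space of these surfaces is that of an explicit space of sections. This is a Madsen--Weiss theorem in ambient dimension four; such a theorem was known in dimension at least five. For unknotted surfaces in $\R^4$ the stable homology is that of $\Omega_0^4(S^4\vee S^5\vee S^7)$. The main step is a finite type relation: homology in degree $i$ has order at most $2i$ with respect to changing the position of tubes.
\end{abstract}
\maketitle

\section{Introduction}

Bott \cite{Bot} and Cattaneo and Rossi \cite{CR} found that the configuration space integrals of perturbative Chern--Simons theory have analogues for long $n$-knots in $\R^{n+2}$. Watanabe \cite{Wa1} evaluated them on the alternating sums of ribbon knots introduced in \cite{HKS}. He related them to the Alexander polynomial, and showed that in higher codimension they give non-zero cohomology classes of the space of knots. The relation with the Alexander polynomial was carried beyond ribbon knots by Leturcq \cite{Let}. The question of what the \emph{whole} cohomology of a knot space is has been answered rationally in codimension at least three, in terms of graph complexes \cite{FTW}.

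In codimension two the embedding calculus behind that answer does not converge, and most of what is known consists of lower bounds. Budney and Gabai \cite{BG} and Watanabe \cite{Wa2} showed that the fundamental group of the space of unknotted long 2-knots has infinite rank. Yoshioka \cite{Yos} detected this by two-loop Bott--Cattaneo--Rossi (BCR) integrals and proved the same for $\pi_2$. Irikura \cite{Iri} obtained further classes in odd ambient dimension. Complete computations exist in high dimensions, in a range of degrees \cite{LM}. For surfaces in $\R^4$ we know of no earlier upper bound in any positive degree.

The cohomology of the moduli space of abstract surfaces becomes computable as the genus tends to infinity, by the theorem of Madsen and Weiss \cite{MW}. Cantero and Randal-Williams \cite{CRW} proved the corresponding theorem for surfaces embedded in a simply connected manifold of dimension at least five. In dimension four, surfaces are knotted and the discs along which one would compress them intersect. What was known there is the statement in degree zero, that surfaces become isotopic after enough handles are added \cite{HK,Boy,BS}.

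In this paper we prove the four-dimensional theorem in all degrees. Let $M$ be a compact connected oriented 4-manifold and $\delta\subset\partial M$ a non-empty oriented link. Call an oriented surface bounding $\delta$ \emph{taut} if it is connected and its peripheral subgroup is the whole fundamental group of its complement. For simply connected $M$, the second condition says that this group is cyclic. Let $\calT(M,\delta)$ be the space of taut surfaces, and let $t$ be the operation of adding a trivial handle. We show (Theorem~\ref{thm:main}) that
\[ H_*(\calT(M,\delta);\Z)[t^{-1}]\cong H_*(\Gamma(M,\delta);\Z), \]
where $\Gamma(M,\delta)$ is a space of sections of a bundle over $M$ that depends only on the tangent bundle. For the space $\calU_g$ of long unknotted surfaces of genus $g$ in $\R^4$ this gives (Theorem~\ref{thm:unknot})
\[ \operatorname*{colim}_{g\to\infty}H_*(\calU_g;\Z)\cong H_*(\Omega^4_0(S^4\vee S^5\vee S^7);\Z). \]
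These groups are finitely generated in each degree. So almost all of the cycles detected by BCR integrals die when trivial handles are added, and what survives is described by Lie words.

The new point of the proof is that it never chooses compressing discs. We use only arcs, along which tubes are attached, and we take alternating sums over $2^N$ choices of such arcs, in the manner of \cite{HKS,Wa1}. These sums vanish on $H_i$ when $N>2i$ (Proposition~\ref{prop:finite}). Hence attaching any tube differs from $t$ by a nilpotent operator, and is invertible once $t$ is. The remaining steps adapt to codimension two the cobordism category method of \cite{GMTW,GRW1,GRW2,RW}. For abstract 4-manifolds, a stable theorem of the same nature is proved in \cite{GRW3} by different means. Our theorem concerns the limit $g\to\infty$, and we do not prove that the limit is attained at a finite genus.

This paper is organized as follows. In \S2 we define the spaces of surfaces, tubes and the scanning map. In \S3 we study spaces of disjoint arcs and prove the finite type relation. In \S4 the main theorem is stated and proved in three steps. In \S5 we compute the stable cohomology of unknotted surfaces and compare it with the BCR classes. In \S6 we state some problems. Appendix~A contains the surgery argument needed for the third step.

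\section{Spaces of surfaces in a 4-manifold}

All manifolds are smooth and oriented, and corners are rounded without mention. Homology has integer coefficients unless we say otherwise. Throughout, $M$ is a compact connected 4-manifold and $\delta\subset\partial M$ is a non-empty link.

\subsection{Surfaces, cords and tubes}\label{ss:cords}
A \emph{surface in $(M,\delta)$} is a compact 2-dimensional submanifold $S$ with $\partial S=\delta$ that is the cylinder over $\delta$ in a fixed collar. It is not parametrized and may have any genus. Spaces of surfaces have the $C^\infty$ topology, and their homotopy types do not depend on the width of the collar. We write $X_S$ for the exterior of $S$ and $\partial_\nu S\subset X_S$ for the normal circle bundle. If $S$ is connected, the image of $\pi_1(\partial_\nu S)$ in $\pi_1(X_S)$ is its \emph{peripheral subgroup}.

A \emph{cord} on $S$ is an embedded arc in the interior of $M$ that meets $S$ exactly in its two end points, called its \emph{feet}, and is not tangent to $S$ there.

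Let $\tau\subset D^2\subset D^3$ consist of two parallel chords with opposite orientations, and put
\[ R_0=[0,1]\times D^3,\qquad P_0=[0,1]\times\tau. \]
Let $P_1\subset R_0$ be obtained from $P_0$ by removing a small disc from each of its two squares and inserting a cylinder, in the hyperplane $[0,1]\times D^2$, around the segment that joins their centres. A \emph{thick cord} on $S$ is an orientation-preserving embedding $e$ of $R_0$ in the interior of $M$ with $e^{-1}(S)=P_0$ as oriented surfaces. Its \emph{core} is the image of that segment. Replacing $e(P_0)$ by $e(P_1)$ is called \emph{attaching a tube}.

The derivative of $e$ frames the normal bundle of the core, in such a way that at each foot the first two vectors span the tangent plane of $S$ with a prescribed orientation. We call a cord with such a framing a \emph{framed cord}. By uniqueness of tubular neighbourhoods, the space of tuples of disjoint thick cords is weakly equivalent to the space of tuples of disjoint framed cords. The framings of a given cord form a non-empty connected space, because $SO(3)/SO(2)$ is simply connected. So the surface $S_\gamma$ obtained by attaching a tube along a cord $\gamma$ is well defined up to isotopy. The following facts are standard; see \cite{Boy}.

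\begin{Lem}\label{lem:cords}
\begin{enumerate}
\item Two cords that are homotopic as paths in $X_S$ with ends in $\partial_\nu S$ are isotopic. The isotopy can be chosen to avoid any finite set of cords disjoint from both.
\item The group $\pi_1(X_{S_\gamma})$ is the quotient of $\pi_1(X_S)$ by the relation that equates the meridians at the two feet, transported along $\gamma$. If both feet are near the base point, the loop $\gamma$ is peripheral for $S_\gamma$.
\end{enumerate}
\end{Lem}
\begin{proof}
A generic one-parameter family of arcs in a 4-manifold has no self-intersections and misses any given arcs. Likewise, points moving generically on a surface do not collide. This gives (1). For (2), removing a neighbourhood of an arc from $X_S$ does not change its fundamental group. The group of $\partial R_0\setminus P_1$ is free on the two meridians, and the group of $R_0\setminus P_1$ is obtained by equating them. Now apply van Kampen's theorem. The last assertion holds because $\gamma$ can be pushed onto the tube.
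\end{proof}

Fix a point of $\delta$. The \emph{stabilization} $t$ pushes a surface slightly into $M$ near this point, and attaches a tube along a fixed small trivial cord in the part of the collar that has been vacated. Thus $t(S)$ is the connected sum of $S$ with an unknotted torus.

\subsection{Taut surfaces and positive cobordisms}
A surface $S$ is \emph{taut} if it is connected and its peripheral subgroup is all of $\pi_1(X_S)$. The word is borrowed from codimension two surgery \cite{Fre}. By Lemma~\ref{lem:cords}(1), any two cords on a taut surface are isotopic. If $M$ is simply connected, the meridian normally generates $\pi_1(X_S)$, and it is central in the peripheral subgroup. In that case a connected surface is taut exactly when $\pi_1(X_S)$ is cyclic. We write $\calT(M,\delta)$ for the space of taut surfaces.

A \emph{tangle} is a compact 1-dimensional submanifold $c\subset D^3$ that agrees with a fixed diameter near $\partial D^3$. It consists of one \emph{long strand} and some circles. A \emph{cobordism} from $c$ to $c'$ is a surface $W\subset[a,b]\times D^3$ that meets the levels $a$ and $b$ transversally in $c$ and $c'$, and agrees with the cylinder over the diameter near $[a,b]\times\partial D^3$. It is \emph{positive} if every component of $W$ meets the level $a$ and the map
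\[ \pi_1(D^3\setminus c)\longrightarrow\pi_1\bigl(([a,b]\times D^3)\setminus W\bigr) \]
is onto. Lemma~\ref{lem:cords} applies to cobordisms as well.

\begin{Lem}\label{lem:positive}
\begin{enumerate}
\item A composite of positive cobordisms is positive. Gluing a positive cobordism, along its incoming end, to a taut surface gives a taut surface.
\item Attaching a tube preserves tautness and positivity.
\item Every surface can be made taut, and every cobordism can be made positive, by attaching tubes along finitely many disjoint cords.
\item A cobordism whose height function is Morse, without interior local minima, is positive.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) follows from van Kampen's theorem, and (2) from Lemma~\ref{lem:cords}(2).

For a surface in (3), take a base point near $\delta$. Use one cord from the base point to each component, and cords with both feet near the base point that represent generators of $\pi_1(X_S)$. For a cobordism, the group of the complement is generated by finitely many meridians, each specified by a path from the base point to $W$. We may include one for each component. Use cords along these paths, starting on the long strand near the level $a$. The result is connected, and its group is generated by the meridian of the long strand.

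For (4), a critical point of index $j$ attaches a cell of dimension $j$ to the surface and a cell of dimension $j+1$ to its complement.
\end{proof}

\subsection{The scanning map}
For a 4-dimensional vector space $E$, let $\calS(E)$ be the one-point compactification of the space of oriented affine 2-planes in $E$. It is the Thom space of the bundle of orthogonal complements over the Grassmannian of oriented 2-planes. We think of the point at infinity as the empty set.

A surface $S\subset M$ determines a section of the bundle $\calS(TM)\to M$. At a point $x$ close to $S$ one records the affine plane in $T_xM$ that approximates $S$, and this plane moves off to infinity as $x$ leaves a tubular neighbourhood. Let $\Gamma(M,\delta)$ be the space of sections that agree over $\partial M$ with the section of the cylinder over $\delta$. We obtain the \emph{scanning map}
\[ s:\calT(M,\delta)\longrightarrow\Gamma(M,\delta), \]
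which is well defined up to homotopy \cite{RW,CRW}. It intertwines $t$ with the map that glues on a fixed section over a collar. The latter is a self-equivalence of $\Gamma(M,\delta)$.

Let $V$ be a non-compact connected 4-manifold with a surface prescribed in a collar of its boundary. Let $\Psi(V)$ be the space of 2-dimensional submanifolds that are closed as subsets and agree with the prescribed surface in the collar. It has the topology of \cite{GRW1,RW}, in which two surfaces are close if they are $C^\infty$-close on a large compact set. We use the following result for the two manifolds defined in \S\ref{ss:hyp}.

\begin{Thm}[Gromov, Randal-Williams]\label{thm:open}
Scanning is a weak equivalence from $\Psi(V)$ to the space of sections of $\calS(TV)\to V$ with the corresponding boundary condition. It is compatible with restriction to open subsets.
\end{Thm}

This is the relative form of Gromov's $h$-principle for open manifolds \cite[\S2.2.2]{Gro}, applied to the sheaf $\Psi$, which is shown to be microflexible in \cite{RW}. It has no restriction on the codimension. See also \cite{CRW}, where it plays the same role as here.

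\section{The space of cords}

Suppose we are given $2N$ pairwise disjoint thick cords $e_j^0,e_j^1$ $(1\le j\le N)$ on the cylinder in the collar of $M$. They are then thick cords on every surface. For $J\subset\{1,\ldots,N\}$, let
\[ T_J:\calT(M,\delta)\longrightarrow\calT(M,\delta) \]
attach tubes along $e_j^1$ for $j\in J$ and along $e_j^0$ for $j\notin J$. In the target we use a thinner collar.

\begin{Prop}\label{prop:finite}
If $N>2i$, then $\sum_J(-1)^{|J|}(T_J)_*=0$ on $H_i(\calT(M,\delta))$.
\end{Prop}

The bound is the one familiar from representation stability for configurations of points on a surface \cite{CEF}. In both situations, collisions have codimension two.

We consider cubes of chain complexes $C_J$, indexed by the subsets $J$ of a finite set, with maps $C_J\to C_{J\setminus\{j\}}$. The \emph{total fibre} $\tfib$ is the iterated homotopy fibre. It maps to the complex indexed by the whole set. For a cube of spaces, we mean the total fibre of the singular chains. We need three standard facts.

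\begin{enumerate}
\item[(F1)] If all the edges in one direction factor compatibly as composites, then the total fibre is an extension of the total fibres of the two cubes so obtained.
\item[(F2)] Let $U_j\subset Z$ $(j\in I)$ be open sets. By Mayer--Vietoris, the total fibre of the cube of their intersections is $C_*(Z,\bigcup_jU_j)$, shifted down by $|I|$.
\item[(F3)] Take a cube of Serre fibrations over $Z$ such that the total fibre of each cube of fibres has no homology below degree $k$. Let $Z_0\subset Z$ be such that $(Z,Z_0)$ has no homology below degree $m$, with any local coefficients. By the Serre spectral sequence, the total fibre of the chains relative to the preimages of $Z_0$ has no homology below degree $m+k$.
\end{enumerate}

\begin{Lem}\label{lem:cube}
Let $S$ be taut, and fix a finite set of disjoint cords on $S$, which we call frozen. For $J\subset\{1,\ldots,N\}$, let $A_J$ be the space of $J$-tuples of framed cords that are disjoint from each other and from the frozen ones. Then the total fibre of the cube $J\mapsto A_J$ has no homology in degrees less than $N/2$.
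\end{Lem}
\begin{proof}
We use induction on $N$, for all sets of frozen cords at once. The case $N=0$ is trivial. The forgetful maps between the spaces $A_J$ are Serre fibrations, by isotopy extension. Write $A=A_{\{N\}}$. This space is connected, by tautness and Lemma~\ref{lem:cords}(1).

For $J\subset\{1,\ldots,N-1\}$, the map that forgets the last cord factors as
\[ A_{J\cup\{N\}}\subset A_J\times A\longrightarrow A_J. \]
By (F1), our total fibre is an extension of
\[ F'=\tfib(J\mapsto A_J)\otimes\widetilde C_*(A) \]
and
\[ F''=\operatorname{hofib}\bigl(\tfib(J\mapsto A_{J\cup\{N\}})\to\tfib(J\mapsto A_J\times A)\bigr). \]
By induction and the connectedness of $A$, the complex $F'$ has no homology below degree $(N-1)/2+1$.

To study $F''$, we forget the $j$-th cord, for $j<N$, in two stages. First we drop the condition that it misses the last cord, and then we drop the cord itself. Apply (F1) in all $N-1$ directions. This filters $\tfib(J\mapsto A_{J\cup\{N\}})$ with one piece $F_I$ for each $I\subset\{1,\ldots,N-1\}$, where the first stage is used in the directions in $I$ and the second stage in the others. The map in the definition of $F''$ is the projection onto $F_\emptyset$. So $F''$ is built from the pieces $F_I$ with $I\ne\emptyset$.

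Fix such an $I$. Put $Z=A_I\times A$, and for $j\in I$ let $U_j\subset Z$ be the open set where the last cord misses the $j$-th. By (F2), $F_I$ is the total fibre of the cube
\[ J\longmapsto C_*\bigl(A_J\times A,\ \text{preimage of }\textstyle\bigcup_{j\in I}U_j\bigr),\qquad I\subset J\subset\{1,\ldots,N-1\}, \]
shifted down by $|I|$. The spaces $A_J\times A$ fibre over $Z$. Their fibres form a cube of the kind in the lemma, with $N-1-|I|$ moving cords and with the cords in $I$ added to the frozen ones.

The complement of $\bigcup_jU_j$ in $Z$ consists of the tuples in which the last cord meets every cord in $I$. Two cords can meet in their interiors, inside a 4-manifold, or at their feet, inside a surface. Either event has codimension two. The cords in $I$ are disjoint, so these $|I|$ events take place at distinct points of the last cord and are independent. By multijet transversality, any family of dimension less than $2|I|$ can be perturbed into $\bigcup_jU_j$, keeping it fixed on a closed set where it already lies there. Thus $(Z,\bigcup_jU_j)$ is $(2|I|-1)$-connected. By (F3) and induction, $F_I$ has no homology below degree
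\[ 2|I|+\frac{N-1-|I|}{2}-|I|=\frac{N-1+|I|}{2}\ge\frac N2.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Write $\calT=\calT(M,\delta)$. Let $Y_J$ be the space of taut surfaces together with a $J$-tuple of disjoint thick cords. The spaces $Y_J$ fibre over $\calT$, and their fibres are weakly equivalent to the spaces $A_J$. By Lemma~\ref{lem:cube} and (F3), $H_i(\tfib Y_\bullet)=0$ for $2i<N$.

The given cords define a map of cubes $\calT\times\{0,1\}^J\to Y_J$. The total fibre of the source is $C_*(\calT)\otimes\widetilde H_0(\{0,1\})^{\otimes N}$. For $x\in H_i(\calT)$, the class $x\otimes([0]-[1])^{\otimes N}$ therefore maps to $H_i(Y_{\{1,\ldots,N\}})$ through $H_i(\tfib Y_\bullet)=0$. Now apply the map $Y_{\{1,\ldots,N\}}\to\calT$ that attaches all $N$ tubes. It sends the image of this class to $\sum_J(-1)^{|J|}(T_J)_*x$.
\end{proof}

\section{Scanning for taut surfaces}

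We write $H_*(\calT(M,\delta))[t^{-1}]$ for the colimit of the homology groups under $t_*$. Since $s$ intertwines $t$ with a self-equivalence, it induces a map on this colimit. The following is our main result.

\begin{Thm}\label{thm:main}
Let $M$ be a compact connected oriented 4-manifold and $\delta\subset\partial M$ a non-empty oriented link. Then scanning induces an isomorphism
\[ H_*(\calT(M,\delta);\Z)[t^{-1}]\xrightarrow{\ \cong\ }H_*(\Gamma(M,\delta);\Z). \]
\end{Thm}

\subsection{Hypotheses}\label{ss:hyp}
Fix a ball $D^3\subset\partial M$ that meets $\delta$ in a diameter $c_0$ and is disjoint from the region where $t$ acts. For a tangle $c$, let $\calT(c)$ be the space of taut surfaces whose boundary is $\delta$ with $c_0$ replaced by $c$. Put
\[ \calH(c)=H_*(\calT(c))[t^{-1}]. \]
Identify $M\cup([a,b]\times D^3)$ with $M$. By Lemma~\ref{lem:positive}(1), gluing a positive cobordism $W$ from $c$ to $c'$ gives a map $\calT(c)\to\calT(c')$. It commutes with $t$, so it induces a map
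\[ W_*:\calH(c)\longrightarrow\calH(c'). \]
Isotopic cobordisms induce the same map. A cobordism without critical points induces an isomorphism.

Put
\[ V=M\cup_{D^3}([0,\infty)\times D^3),\qquad V'=(0,\infty)\times D^3. \]
Along the boundaries we prescribe the surfaces given by $\delta$ and by the cylinder over $c_0$. Let $h:V\to[0,\infty)$ be the height function, equal to $0$ on $M$.

A non-empty finite set $\{a_0<\cdots<a_p\}$ of positive numbers is \emph{admissible} for $S\in\Psi(V)$ if the following hold:
\begin{itemize}
\item each $a_j$ is a regular value of $h|_S$;
\item each $S\cap\{a_{j-1}\le h\le a_j\}$ is positive;
\item $S\cap\{h\le a_0\}$ is taut.
\end{itemize}
For $S\in\Psi(V')$ we omit the last condition. Admissibility is an open condition on $S$. By Lemma~\ref{lem:positive}(1), it passes to non-empty subsets.

Let $E_p$ be the disjoint union, over all $a_0<\cdots<a_p$, of the spaces of those $S\in\Psi(V)$ for which this set is admissible. Define $B_p$ in the same way from $\Psi(V')$. Forgetting one $a_j$ makes $E_\bullet$ and $B_\bullet$ into semi-simplicial spaces, and restriction of surfaces is a map $E_\bullet\to B_\bullet$.

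\subsection{Proof in three steps}
We deduce Theorem~\ref{thm:main} from three claims.

\begin{description}
\item[Claim 1] \emph{Let $C_\gamma$ be the cylinder $[0,1]\times c$ with a tube attached along any cord $\gamma$. Then $(C_\gamma)_*$ is an automorphism of $\calH(c)$.}
\item[Claim 2] \emph{For every positive cobordism $W$, the map $W_*$ is an isomorphism.}
\item[Claim 3] \emph{The forgetful maps $|E_\bullet|\to\Psi(V)$ and $|B_\bullet|\to\Psi(V')$ are weak equivalences.}
\end{description}

Claim 3 is proved in Appendix~A.

\medskip\noindent{\bf Proof of Claim 1.}
Stack $N$ copies of the cylinder in the collar, and let $e_j^1$ be a thickening of the copy of $\gamma$ in the $j$-th one. Let $e_1^0,\ldots,e_N^0$ be trivial cords in the region where $t$ acts. Then $T_J$ is homotopic to $C_\gamma^{|J|}\,t^{N-|J|}$. The maps $C_\gamma$ and $t$ commute, so Proposition~\ref{prop:finite} says that
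\[ \bigl(t_*-(C_\gamma)_*\bigr)^{2i+1}=0\quad\text{on }H_i(\calT(c)). \]
On each homogeneous part of $\calH(c)$, the map $(C_\gamma)_*$ is thus the sum of the invertible operator $t_*$ and a nilpotent operator that commutes with it. \qed

\medskip\noindent{\bf Proof of Claim 2.}
After an isotopy, $W$ is a composite of cobordisms without critical points, births, saddles and deaths.

\emph{Saddles.} Let $\sigma$ be a saddle and $\bar\sigma$ the reversed saddle. Both are positive. Each of the two composites $\bar\sigma\sigma$ and $\sigma\bar\sigma$ is a cylinder with one tube attached, along the core of the band. By Claim 1 both composites act invertibly, and hence so does $\sigma$.

\emph{Deaths.} Suppose that a circle $O$, bounding a disc disjoint from the rest of the tangle, dies. Join the long strand to $O$ by an arc that misses the interior of the disc. Push a finger of the long strand along this arc, and split off $O$ by a saddle. Following this by the death gives a cobordism isotopic to a cylinder. So the death acts invertibly. This proves the claim when $W$ has no births.

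\emph{The general case.} In a level just above each birth, choose a cord from the new circle to the long strand that misses the interior of the small disc bounded by the new circle. Let $W'$ be obtained by attaching tubes along these cords $\gamma_1,\ldots,\gamma_r$. Each tube consists of two saddles, and the lower one cancels the birth by an isotopy. So $W'$ is isotopic to a cobordism without births, and $W'_*$ is an isomorphism.

On the other hand, $W$ is positive. Every component of $W$ meets the incoming level, so the feet of each $\gamma_j$ can be slid to that level. By surjectivity on fundamental groups, the whole cord can then be homotoped into it. By Lemma~\ref{lem:cords}(1), the cords can be isotoped, staying disjoint, into successive layers of the incoming collar. Therefore
\[ W'_*=W_*\circ(C_{\gamma_r})_*\circ\cdots\circ(C_{\gamma_1})_*. \]
Claim 1 now shows that $W_*$ is an isomorphism. \qed

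\medskip\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Fix $a_0<\cdots<a_p$. On the corresponding summand of $E_p$, restriction to $\{h\le a_p\}$ is a weak equivalence onto a space of compact surfaces, because the rest of the surface can be pushed to infinity. The same holds for $B_p$ and $\{a_0\le h\le a_p\}$. Between these spaces of compact surfaces, restriction is a Serre fibration, by isotopy extension. So the homotopy fibre of $E_p\to B_p$ over a surface $S$ is $\calT(c)$, where $c$ is the section of $S$ at the level $a_0$. On these fibres the face map $d_0$ glues on the positive cobordism $S\cap\{a_0\le h\le a_1\}$, and the other face maps are equivalences.

The map $t$ acts on $E_\bullet$ over $B_\bullet$. Let $E_\bullet^\infty$ be its mapping telescope. The homotopy fibres of $E_p^\infty\to B_p$ have homology $\calH(c)$. By Claim 2, all face maps induce isomorphisms on their homology.

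We use the criterion of McDuff and Segal \cite[Proposition~4]{MS}; see also \cite{ERW}. It says that if the face maps of a map of semi-simplicial spaces induce homology isomorphisms on all homotopy fibres, then each homotopy fibre in simplicial degree zero maps by a homology isomorphism to the homotopy fibre of the map of realizations. Apply it at the cylinder over $c_0$. We find that $\calH(c_0)$ is the homology of the homotopy fibre of $|E_\bullet^\infty|\to|B_\bullet|$.

By Claim 3, this homotopy fibre is the telescope, under $t$, of the homotopy fibre of $\Psi(V)\to\Psi(V')$. By Theorem~\ref{thm:open}, the latter is the homotopy fibre of the restriction map between spaces of sections, which is $\Gamma(M,\delta)$. On it $t$ is an equivalence. Finally, the composite from $\calT(c_0)=\calT(M,\delta)$ to $\Gamma(M,\delta)$ is the scanning map. \qed

\medskip
The fibre $\calS(\R^4)$ is a simply connected finite complex. So each component of $\Gamma(M,\delta)$ is nilpotent and of finite type, and we obtain the following.

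\begin{Cor}\label{cor:fg}
Let $S$ be a taut surface in $(M,\delta)$, and let $\calT_g$ be the space of surfaces isotopic to $t^g(S)$. Then $\operatorname{colim}_gH_i(\calT_g)$ is finitely generated for every $i$. It is the $i$-th homology group of the component of $s(S)$ in $\Gamma(M,\delta)$.
\end{Cor}

\section{Stable cohomology classes of unknotted surfaces}

Let $M=D^4$ and let $\delta$ be the unknot. Let $\calU_g$ be the space of surfaces isotopic to $t^g(D^2)$. It is a model for the space of long unknotted surfaces of genus $g$ in $\R^4$.

\begin{Thm}\label{thm:unknot}
There is an isomorphism
\[ \operatorname*{colim}_{g\to\infty}H_*(\calU_g;\Z)\cong H_*(\Omega_0^4(S^4\vee S^5\vee S^7);\Z). \]
\end{Thm}
\begin{proof}
The tangent bundle of $D^4$ is trivial. Hence $\Gamma(D^4,\delta)\simeq\Omega^4\calS(\R^4)$, and all components of this space are equivalent.

Let $G$ be the Grassmannian of oriented 2-planes in $\R^4$. The unit circle bundle of the bundle of orthogonal complements is the Stiefel manifold $V_2(\R^4)\cong S^2\times S^3$. So $\calS(\R^4)$ is the mapping cone of $V_2(\R^4)\to G$. This mapping cone is the quotient of the join $S^1*V_2(\R^4)$ by the diagonal circle action, which is free. Therefore
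\[ \Omega^4\calS(\R^4)\simeq\Omega^4(S^1*V_2(\R^4))\simeq\Omega^4\Sigma^2(S^2\times S^3)\simeq\Omega^4(S^4\vee S^5\vee S^7). \]
Now apply Corollary~\ref{cor:fg}.
\end{proof}

\begin{Cor}\label{cor:rational}
We have $\operatorname{colim}_gH_1(\calU_g;\Z)\cong\Z\oplus\Z/2$. Let $L$ be the free graded Lie algebra over $\Q$ on generators $x,y,z$ of degrees $3,4,6$. Then $\lim_gH^*(\calU_g;\Q)$ is a free graded commutative algebra with $\dim L_{i+3}$ generators in each degree $i\ge1$. The first generators have degrees
\[ 1,\ 3,\ 3,\ 4,\ 6,\ 7,\ 7,\ 8. \]
\end{Cor}
\begin{proof}
The first group is $\pi_5(S^4\vee S^5\vee S^7)=\Z/2\oplus\Z$. The rational homotopy Lie algebra of this wedge of spheres is $L$, so $\pi_i$ of its fourfold loop space is rationally $L_{i+3}$. The rational cohomology of a connected loop space of finite type is free on the dual of its homotopy groups. The listed generators correspond to $y$, $z$, $[x,x]$, $[x,y]$, $[x,z]$, $[y,z]$, $[x,[x,y]]$ and $[y,[y,x]]$.
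\end{proof}

By Smale's theorem that $\mathrm{Diff}_\partial(D^2)$ is contractible, $\calU_0$ is the component of the unknot in the space of long embeddings $\R^2\to\R^4$. It is an $H$-space, so its rational homotopy groups inject into its rational homology. Thus $H_1(\calU_0;\Q)$ and $H_2(\calU_0;\Q)$ are infinite-dimensional, as detected by the two-loop and three-loop BCR integrals \cite{Yos}. Corollary~\ref{cor:rational} determines what becomes of such cycles.

\begin{Cor}
For every $i$, the classes in $H_i(\calU_0;\Q)$ that become zero after finitely many trivial handles are added form a subspace of finite codimension. The codimension is at most one for $i=1$, and it is zero for $i=2$.
\end{Cor}

\section{Surfaces other than taut}

We end with three questions that our argument does not settle.

The Alexander polynomial of a 2-knot does not change when trivial handles are added, since the group does not change. Hence a 2-knot with non-cyclic group never becomes taut in this way. The proof of Theorem~\ref{thm:unknot} suggests an answer for such knots. Let $K$ be a long 2-knot with group $\pi$. Let $T_\pi$ be the homotopy pushout of
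\[ B\pi\longleftarrow S^1\times V_2(\R^4)\longrightarrow V_2(\R^4), \]
where the left map is given by the meridian. For $\pi=\Z$, this is the join that appeared above.

\begin{Prob}
Consider surfaces together with an isomorphism from their group to $\pi$ that preserves the meridian. Does the component of $t^g(K)$ in this space have the homology of $\Omega_0^4T_\pi$ in the limit $g\to\infty$?
\end{Prob}

\begin{Prob}
Is $H_i(\calU_g)\to H_i(\calU_{g+1})$ an isomorphism when $g$ is large compared with $i$? Is $H_i(\calU_g)$ finitely generated for some $g$ and some $i>0$?
\end{Prob}

\begin{Prob}
Extend Theorem~\ref{thm:main} to $2q$-dimensional submanifolds of a $(2q+2)$-manifold, with cords replaced by $q$-discs. Collisions of such discs again have codimension two.
\end{Prob}

\appendix
\section{Surgery in families}

We prove Claim 3. The method is that of \cite[\S6]{GMTW} and \cite{GRW2}: a surgery is turned into a homotopy by pushing it to infinity. We give the proof for $E_\bullet$. The proof for $B_\bullet$ is the same, with every statement about tautness omitted.

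\subsection{The standard move}
Let $D'\subset D^3$ be a small ball between the two chords of $\tau$. Put
\[ R=R_0\cup([1,3]\times D'), \]
and let $u:R\to[0,3]$ be the first coordinate. We define surfaces $P_r\subset R$ for $0\le r\le1$, which agree with $P_0$ near $\partial R$ and interpolate between the surfaces $P_0$ and $P_1$ of \S\ref{ss:cords}.

For $r\le1/2$, push a finger from each square of $P_0$ into the space between them. Then push both fingers straight up $[1,3]\times D'$ until their tips lie in $\{u>2\}$. At $r=1/2$, join the two tips inside $\{u>2\}$. This produces a tube in the shape of an arch. For $r>1/2$, lower the arch by an isotopy until the surface is $P_1$.

We keep the fingers rising as they move away from the squares. Then, as $u$ increases, the level curves of $P_r$ change only by saddles and deaths. As in Lemma~\ref{lem:positive}(4), this gives the second of the following properties.
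\begin{enumerate}
\item[(P1)] The family $P_r$ is continuous except at $r=1/2$, where it changes only inside $\{u>2\}$.
\item[(P2)] Let $1<b<b'<2$ be regular values of $u|_{P_r}$. Let $Q$ be either $R\cap\{u\le b\}$ or $R\cap\{b\le u\le b'\}$. Then every component of $P_r\cap Q$ meets the bottom level of $Q$, and $\pi_1(Q\setminus P_r)$ is generated by the group of the complement of $P_r$ in that level.
\end{enumerate}

\subsection{Walls}
Let $S_x$ be a family in $\Psi(V)$, parametrized by a compact space $X$. A \emph{set of walls} is a finite set of numbers $a>0$, each with a closed set $K_a\subset X$. We require that the interiors of the $K_a$ cover $X$, and that $a$ is a regular value of $h|_{S_x}$ for $x\in K_a$. The wall $a$ is \emph{active} at $x$ if $x\in K_a$. The set of walls is \emph{admissible at $x$} if the active walls are admissible for $S_x$.

If the walls are admissible everywhere, a partition of unity subordinate to the interiors of the $K_a$ lifts the family to $|E_\bullet|$. Two sets of walls whose union is admissible give homotopic lifts, by linear interpolation. Conversely, every lift is homotopic through lifts to one of this kind. Indeed, if $\varphi_a$ are its barycentric coordinates, take $K_a=\{\varphi_a\ge\kappa\}$ for a small $\kappa>0$.

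Now take a family $S_x$ over $D^k$ with a lift over $\partial D^k$. We must deform it, as a map of pairs, to a family that lifts over all of $D^k$. We may assume that it is radially constant near the boundary, and that the lift is given by walls. Extend these walls radially over a collar. By Sard's theorem, we can add further walls, active only in the interior, to get a set of walls over $D^k$. It is admissible on $\partial D^k$.

Choose $\varepsilon>0$ so that the intervals $I_a=[a-\varepsilon,a+\varepsilon]$ are positive, are disjoint, and consist of regular values of $h|_{S_x}$ for $x\in K_a$. We call the sets $h^{-1}(I_a)$ \emph{thick walls}.

Fix a number $H$ above all the $I_a$, and put $V_H=\{h<H\}$. There is an isotopy of embeddings, from the identity of $V$ to a diffeomorphism onto $V_H$, that is fixed on and below the thick walls. Pulling surfaces back along it disturbs no wall. So it is enough to deform the restrictions $S_x\cap V_H$ as surfaces in $V_H$.

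We shall construct a homotopy $S_{x,r}$ of these restrictions with the following property, for all $(x,r)$ in $\Lambda=(\partial D^k\times[0,1])\cup(D^k\times\{1\})$.
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{Every non-empty finite set of regular values of $h|_{S_{x,r}}$ that lie in intervals $I_a$ with $a$ active at $x$ is admissible for $S_{x,r}$.}
\end{equation}
This suffices. By Sard's theorem and compactness, we can choose a set of walls over $\Lambda$ from such regular values, including the original walls over $\partial D^k\times\{0\}$. By \eqref{eq:star} it is admissible. So the family lifts over $\Lambda$, and the lift extends the given one up to homotopy.

\subsection{Tethered cords}
Fix $x\in D^k$. A \emph{tethered cord} on $S_x$ is a cord $\gamma$ together with an arc, its \emph{tether}, from an interior point of $\gamma$ to a point with $h>H$. Both lie outside the fixed collar, and the tether is otherwise disjoint from $S_x$ and $\gamma$. We impose two conditions.
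\begin{itemize}
\item The cord misses the active thick walls.
\item The tether crosses each active thick wall above $\gamma$ once, with $h$ having positive derivative along it there. It misses the other active thick walls.
\end{itemize}
A finite set of disjoint tethered cords is a \emph{complete system} if the active walls become admissible when tubes are attached along its cords.

Complete systems exist. The cords are supplied by Lemma~\ref{lem:positive}(3). The tethers exist because $S_x$ has codimension two and has no critical points in the active thick walls. Moreover, a complete system is a 1-complex in a 4-manifold. By general position, it can be chosen disjoint from any finite number of given ones.

A complete system at $x$ can be \emph{transported} to the points $x'$ of a neighbourhood of $x$. By isotopy extension there are diffeomorphisms $\phi_{x'}$, depending continuously on $x'$, with $\phi_x$ the identity, that carry $S_x$ to $S_{x'}$ on a large compact set. We can choose them to preserve $h$ on the thick walls active at $x$. The sets $K_a$ are closed, so every wall active at $x'$ is active at $x$. Hence the image of the system under $\phi_{x'}$ is a complete system at $x'$.

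The next lemma takes the place of the flag complex argument of \cite{GRW2}.

\begin{Lem}\label{lem:cover}
There are a finite open cover $\{O_\lambda\}$ of $D^k$ and transported complete systems $\Sigma_\lambda(x)$, defined for $x\in\overline O_\lambda$, such that $\Sigma_\lambda(x)$ and $\Sigma_\mu(x)$ are disjoint whenever $\lambda\ne\mu$ and both are defined.
\end{Lem}
\begin{proof}
Put $Y^k=D^k$. We proceed by descending induction on $j$. Suppose we have a $j$-dimensional polyhedron $Y^j\subset D^k$ and finitely many transported systems, each defined on a compact set. At a point $y\in Y^j$, choose a complete system disjoint from all the earlier systems that are defined at $y$. Transport it to a neighbourhood of $y$ so small that it stays disjoint from each earlier system wherever both are defined. Triangulate $Y^j$ so finely that each $j$-simplex has a compact neighbourhood inside one of these neighbourhoods, and assign to it the corresponding system. Let $Y^{j-1}$ be the $(j-1)$-skeleton of this triangulation.

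Now choose the open sets by ascending induction on $j$. Suppose that $Y^{j-1}$ has been covered. The parts of the $j$-simplices of $Y^j$ that remain uncovered are compact and pairwise disjoint. Give them open neighbourhoods with pairwise disjoint closures, inside the domains of their systems. Two systems from the same stage then have disjoint domains, and two systems from different stages are disjoint by construction.
\end{proof}

Let $x_\lambda$ be the point from which $\Sigma_\lambda$ was transported. Thicken each tethered cord of $\Sigma_\lambda(x_\lambda)$ to an embedding of $R$ with the following properties.
\begin{itemize}
\item The preimage of $S_{x_\lambda}$ is $P_0$, and $R_0$ is a thick cord that misses the active thick walls.
\item The cylinder $[1,3]\times D'$ follows the tether. It meets each active thick wall either not at all or in one subcylinder of $\{1<u<2\}$, on which $h$ is a function of $u$ with positive derivative.
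\item The part $\{u\ge2\}$ lies in $\{h>H\}$.
\end{itemize}
Transport these embeddings by the diffeomorphisms $\phi_{x'}$. If they are thin enough, then by compactness they keep these properties over $\overline O_\lambda$, and all the embeddings defined at any one point $x$ are pairwise disjoint. We call them \emph{models}.

\begin{Lem}\label{lem:moves}
Suppose that the active walls are admissible for a surface $S$, and that $h|_S$ has no critical points in the active thick walls. In each of finitely many disjoint models on $S$, replace $P_0$ by some $P_r$. Then the resulting surface $S'$ satisfies \eqref{eq:star}.
\end{Lem}
\begin{proof}
Let $a'<a''$ be regular values of $h|_{S'}$ in active intervals, and put $\Delta=\{a'\le h\le a''\}$. The cobordism $S\cap\Delta$ is positive, because $S$ is a product in the thick walls. Each model meets $\Delta$ either not at all or in a set $Q$ as in (P2).

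Let $\Delta^\circ$ be $\Delta$ with these sets removed. They are regular neighbourhoods of 1-complexes. So their removal changes neither the fundamental group of the complement of $S$ in $\Delta$, nor that of the complement of $S$ in the level $a'$. By van Kampen's theorem, $\pi_1(\Delta\setminus S')$ is generated by the images of $\pi_1(\Delta^\circ\setminus S)$ and of the groups $\pi_1(Q\setminus P_r)$. The first of these comes from the level $a'$, by positivity of $S\cap\Delta$. By (P2), each of the others comes from the bottom level of $Q$. That level lies either in the level $a'$ or in the frontier of $\Delta^\circ$. So $\pi_1(\Delta\setminus S')$ is generated from the level $a'$.

The surface $S\cap\Delta^\circ$ is $S\cap\Delta$ with some discs removed. By (P2), each new piece is connected either to it or to the level $a'$. So every component of $S'\cap\Delta$ meets that level, and $S'\cap\Delta$ is positive.

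Now take $\Delta=\{h\le a'\}$, so that $S\cap\Delta$ is taut. Each non-empty $Q$ has the form $R\cap\{u\le b\}$. The same argument shows that $S'\cap\Delta$ is connected, and that $\pi_1(\Delta^\circ\setminus S)$ maps onto $\pi_1(\Delta\setminus S')$. The former group is generated by loops in the normal circle bundle of $S\cap\Delta^\circ$, which is part of $S'$. So $S'\cap\Delta$ is taut.
\end{proof}

\subsection{Proof of Claim 3}
Choose continuous functions $\rho_\lambda:D^k\to[0,1]$, supported in $O_\lambda$, such that at every point at least one of them equals $1$. Define $S_{x,r}$ as follows. For every $\lambda$ with $x\in O_\lambda$, and every model of $\Sigma_\lambda(x)$, replace $P_0$ by $P_{r\rho_\lambda(x)}$. Then intersect the result with $V_H$. The models are disjoint, so this is well defined. By (P1), every discontinuity lies above the height $H$. Thus $S_{x,r}$ is a homotopy in $\Psi(V_H)$, and it starts at $S_x\cap V_H$.

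If $x\in\partial D^k$, the active walls are admissible for $S_x$. Lemma~\ref{lem:moves}, applied to $S_x$, gives \eqref{eq:star} for all $r$.

If $r=1$, choose $\lambda$ with $\rho_\lambda(x)=1$. In the models of $\Sigma_\lambda(x)$ we have replaced $P_0$ by $P_1$, that is, we have attached the tubes of a complete system. Let $S$ be $S_x$ with these tubes. The active walls are admissible for $S$, and $S$ agrees with $S_x$ in the active thick walls. Lemma~\ref{lem:moves}, applied to $S$ and the remaining models, gives \eqref{eq:star}.

Hence \eqref{eq:star} holds on all of $\Lambda$, and $|E_\bullet|\to\Psi(V)$ is a weak equivalence. \qed

\end{document}
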